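\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\as}{\mathrm{as}}
\newcommand{\cre}{\mathrm{cr}}

\title[Quantum Electrodynamics of Atomic Collisions]{Quantum Electrodynamics of Atomic Collisions: Asymptotic Completeness without Infrared Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

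\begin{abstract}
A system of $n$ neutral atoms interacting with the quantized electromagnetic field is studied, for arbitrary $n$. Each atom has a finite mass $m$, finitely many internal levels and an electric dipole moment, as in the model of Ballesteros, Faupin, Fr\"ohlich and Schubnel. The atoms interact through the field and through weak short-range potentials. Photons are massless and there is no infrared cutoff. For small coupling, and under the Fermi Golden Rule condition, asymptotic completeness is proven below any given energy smaller than $mc^2/2$: every state approaches, in norm, a state of $n$ freely moving dressed atoms in their ground states and of free photons. In particular, the scattering matrix is unitary and only finitely many soft photons are emitted. The proof combines a non-unitary dressing transformation with resolvent estimates that are uniform through all thresholds and resonances.
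\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of neutral atoms that move in space and exchange photons. Its starting point is the work \cite{BFFS}, which shows that a single atom of finite mass has a dressed ground state and that its excited states become resonances. Behind these spectral results stands a dynamical picture. Excited atoms should decay, the radiation should escape, and after a long time nothing should be left but ground-state atoms and photons in free motion. This statement is called asymptotic completeness. We prove it for any number of atoms.

For a confined system, asymptotic completeness was proven in \cite{DG} for massive bosons and in \cite{FGS1} for photons with an infrared cutoff. Without a cutoff, it is known for perturbations of the harmonic oscillator \cite{Sp} and for the weakly coupled spin-boson model \cite{FS,DGK}, where the proofs rest on the photon number bound of \cite{DK}; see \cite{Ge,FS} for conditional results in other models. For one moving electron or one moving atom it was proven in \cite{FGS2,FGS3}, with an infrared cutoff and for speeds below $c/3$. For two moving particles, scattering states were constructed in \cite{Al} for a massive field and in \cite{DP1,DP2} for a massless one. We know of no earlier completeness theorem for two or more independently moving atoms coupled to massless photons.

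Several atoms pose problems that a single atom does not. A photon emitted by one atom can excite another one much later, and this can happen repeatedly. On resonance, such processes are not small in the coupling constant. Moreover, radiation can carry away any part of the energy, so no restriction on the total energy keeps the relative velocities away from zero. One has to rule out that the atoms stay close to each other while emitting infinitely many, ever softer photons.

Our method differs from the propagation estimates of \cite{DG,FGS1}. We transform the Hamiltonian into an operator to which Kato's theory of smooth perturbations \cite{Ka} applies, and we obtain a field-theoretic counterpart of the theorem of Iorio and O'Carroll \cite{IO} on $n$-body systems with weak potentials. All estimates are made in terms of the energy of the photons. Control of their number comes out at the end.

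\subsection{The Model}

\subsubsection{The atoms and the field}
We use units with $\hbar=c=m=1$. The internal Hamiltonian of an atom is a matrix $h$ on $\C^N$ with eigenvalues $0=E_1<E_2<\dots<E_N$ and orthonormal eigenvectors $\ee_1,\dots,\ee_N$. Its dipole moment is a triple $d=(d^1,d^2,d^3)$ of hermitian matrices. Atom $j$ has position $x_j$ and momentum $p_j$, and $x_{ij}:=x_i-x_j$.

Let $\cF$ be the photon Fock space, $\Omega$ the vacuum, and $H_f$, $P_f$, $N_f$ the energy, momentum and number of the photons. We write $\omega=|k|$ and $\hat k=k/\omega$. The polarization vectors are absorbed in the annihilation operator $a(k)$, which thus has three components and is transverse; scalar products in $\C^3$ are understood. If $g(k)$ is a triple of matrices, we set
\[
a_j^*(g):=\int g(k)e^{-\ii k\cdot x_j}a^*(k)\,dk,\qquad a_j(g):=a_j^*(g)^*,
\]
where the matrices act on atom $j$. The coupling of the dipole to the electric field is
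\[
\Phi_j:=a_j(G)+a_j^*(G),\qquad G(k):=-\ii\,\omega^{1/2}e^{-\omega^2/2\sigma_\Lambda^2}\big(d-\hat k(\hat k\cdot d)\big)=\sum_{b=1}^3d^b g_b(k).
\]

\subsubsection{The Hamiltonian}
On $\cH:=L^2(\R^3;\C^N)^{\otimes n}\otimes\cF$ we consider
\[
H:=\sum_{j=1}^n\Big(\frac{p_j^2}2+h_j+\lambda\Phi_j\Big)+H_f+V,\qquad V:=\sum_{i<j}V_{ij}(x_{ij}).
\]
Here $V_{ij}(x)$ is a hermitian matrix acting on the internal states of atoms $i$ and $j$, and
\[
\|V\|_s:=\max_{i<j}\,\sup_x\,\la x\ra^{2s}\|V_{ij}(x)\|<\infty\quad\text{for some }s>1 .
\]
By the Kato--Rellich theorem, $H$ is self-adjoint. We assume that
\begin{equation}\label{FGR}
\text{for every } l\ge2 \text{ there is } l'<l \text{ with } \la\ee_{l'},d\,\ee_l\ra\neq0 .
\end{equation}
This is equivalent to the Fermi Golden Rule condition of \cite[Proposition 1.2]{BFFS}.

\subsubsection{Dressed atoms}
For $n=1$, the fibre of $H$ at total momentum $p$ is
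\[
H(p)=\tfrac12(p-P_f)^2+h+H_f+\lambda\Phi\quad\text{on }\C^N\otimes\cF ,
\]
where operators without an atom index are taken at $x=0$. We use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{BFFS}; see also \cite{FFS}}]\label{input}
Let $0<\nu<1$. For $|p|<\nu$ and $|\lambda|$ small enough, $E(p):=\inf\sigma(H(p))$ is a simple eigenvalue. This eigenvalue and an associated eigenvector are analytic in $p$ and $\lambda$.
\end{theorem}

We denote by $\psi(p)$ the unit eigenvector with $\la\ee_1\otimes\Omega,\psi(p)\ra>0$. Given vectors $\phi_l(p)\in\C^N\otimes\cF$, with $m$-photon components $\phi_l^{(m)}$, we define the \emph{pure creation operator}
\begin{equation}\label{Cr}
\Cr_j(\phi):=\sum_{l,m}\frac1{\sqrt{m!}}\int a^*(k_1)\cdots a^*(k_m)\,e^{-\ii(k_1+\dots+k_m)\cdot x_j}\,\phi_l^{(m)}(p_j;k_1,\dots,k_m)\,\la\ee_l|\,dk .
\end{equation}
It replaces a bare atom in level $l$ with momentum $p$ by $\phi_l(p)$. Pure creation operators of different atoms commute with each other and with $a^*(k)$.

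\subsubsection{Scattering states}
On $L^2(\R^{3n})\otimes\cF$, viewed as the subspace of $\cH$ on which all atoms are in level $1$, let
\[
H_\as:=\sum_jE(p_j)+H_f .
\]
For $\Sigma<1/2$ put $\cH^\Sigma:=\Ran\mathbf 1(H<\Sigma)$ and $\cH_\as^\Sigma:=\Ran\mathbf 1(H_\as<\Sigma)$. For small $\lambda$, the momenta $|p_j|$ are bounded by some $\nu<1$ on $\cH_\as^\Sigma$; see \eqref{linear}. On this space we set
\[
I:=\Cr_1(\psi)\cdots\Cr_n(\psi),
\]
with $\phi_1=\psi$ in \eqref{Cr}. This is the usual identification by renormalized creation operators \cite{Al,DP1}.

\subsection{Main Results}

\begin{theorem}\label{main}
Assume \eqref{FGR}, and let $n\ge1$, $s>1$ and $0<\Sigma<1/2$. There are $\lambda_c,v_c>0$ such that the following holds for $0<\lambda<\lambda_c$ and $\|V\|_s<v_c$.
\begin{itemize}
\item[a)] The wave operators
\[
W_\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{\ii tH}Ie^{-\ii tH_\as}
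\]
exist on $\cH_\as^\Sigma$, are isometric, and intertwine $H_\as$ and $H$.
\item[b)] They are complete: $\Ran W_+=\Ran W_-=\cH^\Sigma$. Hence $W_+^*W_-$ is unitary on $\cH_\as^\Sigma$.
\item[c)] For every $\varphi\in\cH^\Sigma$,
\[
\lim_{r\to\infty}\ \sup_{t\in\R}\|\mathbf 1(N_f>r)e^{-\ii tH}\varphi\|=0 .
\]
\end{itemize}
\end{theorem}

Let $P_j$ be the projection onto the excited levels of atom $j$. The next result bounds the total time that the dressed atoms spend in excited states, or close to each other.

\begin{proposition}\label{sojourn}
Under the same hypotheses there are a constant $C$, independent of $\lambda$ and $V$, and an invertible operator $U$ with $\|U-1\|\le C\lambda^{2/3}$, such that for all $\varphi\in\cH^\Sigma$ and $i\neq j$,
\[
\int_\R\|P_jUe^{-\ii tH}\varphi\|^2dt\le\frac C{\lambda^2}\|\varphi\|^2,\qquad
\int_\R\|\la x_{ij}\ra^{-s}Ue^{-\ii tH}\varphi\|^2dt\le C\|\varphi\|^2 .
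\]
\end{proposition}

\begin{remarks}\leavevmode
\begin{itemize}
\item The life time of a resonance of one atom is of order $\lambda^{-2}$. Proposition \ref{sojourn} says that no choice of the initial state of the atoms and photons traps an excitation for longer than a fixed multiple of this time.
\item The bound $\Sigma<1/2$, that is $\Sigma<mc^2/2$, keeps the atoms slower than light. It corresponds to the condition $|p|<mc$ of \cite{BFFS}.
\item If $V$ is invariant under permutations of the atoms, so are $W_\pm$. The theorem then holds for identical bosons or fermions as well.
\item The constants $\lambda_c$ and $v_c$ depend on $n$ and $\Sigma$. Potentials strong enough to bind molecules are not covered. The forces transmitted by the field, such as van der Waals forces and resonant energy transfer, are included, and are present even if $V=0$.
\end{itemize}
\end{remarks}

\subsection{Strategy of Proof and Sketch of Methods}

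We introduce a norm $[u]$ that measures whether a collision or a decay is taking place in the state $u$. It records the field energy near each atom, the excitation of the atoms, and the proximity of two atoms. An operator $X$ with $|\la v,Xu\ra|\le C[v][u]$ is a smooth perturbation in the sense of Kato. The interaction $\Phi_j$ is not of this kind, because it creates photons from an isolated ground-state atom.

In Section \ref{sec:dress} we remove all such terms exactly. This follows Friedrichs' idea of reducing to a persistent interaction \cite{Fri}. We construct $U$ such that
\[
UHU^{-1}=K+\text{a small smooth perturbation},
\]
where $K$ contains only the processes in which an atom emits a photon and drops to a lower level, and their inverses. The operator $U$ is built from the exact ground state $\psi(p)$, so no infrared iteration is needed.

The interaction in $K$ is smooth, but not small. In Section \ref{sec:ind} we switch it on for one atom at a time. The key point is that an atom which has just emitted a photon is unlikely to absorb one later. It cannot catch up with the photon it emitted. Its recoil spreads its wave function, so that it misses other incoming photons. And the radiation of the other atoms decays with the distance.

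Section \ref{sec:proof} deduces the main results. The estimates on $\psi(p)$ and on the free resolvent are proven in the appendices.

\section{Parameters of the Problem, Notations}

\subsection{Parameters}
We may assume that $1<s\le5/4$. We fix numbers
\[
\Sigma<\Sigma_0<\Sigma_1<\Sigma_2<\nu^2/2,\qquad\nu<1,\qquad\mu:=13/25,
\]
and a real function $\theta\in C_c^\infty(\{|p|<1\})$ equal to $1$ for $|p|\le\nu$. We set
\[
\kappa:=\lambda^{2/3}+\|V\|_s ,
\]
and always assume that $\kappa$ is small. The notation $a\lesssim b$ means $a\le Cb$, with $C$ independent of $\lambda$, $V$ and the spectral parameter. We write $\hat\omega:=\min(\omega,1)$, and likewise $\hat\sigma$ for a number $\sigma>0$.

\subsection{The free Hamiltonian}
Let $G_\downarrow$ consist of the matrix elements $G_{l'l}$ with $l'<l$, and $G_\uparrow$ of those with $l'\ge l\ge2$. Then $GP=G_\downarrow+G_\uparrow$. We put
\[
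A_j:=a_j(G_\downarrow),\qquad W:=\sum_j(A_j+A_j^*).
\]
The operator $A_j^*=A_j^*P_j$ strictly lowers the level of atom $j$.

Set $\psi_1:=\psi$. For $l\ge2$ and $|p|<1$ we use the approximate dressed state $\psi_l:=\ee_l\otimes\Omega+\lambda\psi_l'+\lambda^2\psi_l''$, where
\begin{align*}
\psi_l'&:=-\sum_{l'\ge l}\ee_{l'}\otimes a^*\Big(\frac{G_{l'l}(k)}{E_{l'}-E_l+\omega-p\cdot k+k^2/2}\Big)\Omega,\\
\psi_l''&:=\sum_{l'\ge2,\ l'\neq l}\frac{\la\ee_{l'}\otimes\Omega,\Phi\psi_l'\ra+\la\psi_{l'}',a^*(G_\downarrow)\,\ee_l\otimes\Omega\ra}{E_l-E_{l'}}\ \ee_{l'}\otimes\Omega .
\end{align*}
We define real dispersion laws on $\R^3$ by
\[
\eps_1:=\frac{p^2}2+\theta\Big(E-\frac{p^2}2\Big),\qquad
\eps_l:=\frac{p^2}2+E_l+\lambda^2\theta\,\la\ee_l\otimes\Omega,\Phi\psi_l'\ra\quad(l\ge2).
\]
These choices are made so that, for $l,l'\ge2$ and $|p|\le\nu$,
\begin{equation}\label{exc}
(H(p)-\eps_l)\psi_l=\lambda a^*(G_\downarrow)\,\ee_l\otimes\Omega+O(\lambda^2),\qquad
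\la\psi_{l'},(H(p)-\eps_l)\psi_l\ra=O(\lambda^3).
\end{equation}
Conjugation by $(-1)^{N_f}$ changes the sign of $\lambda$. By Theorem \ref{input}, $E-p^2/2$ and $\psi^{(0)}-\ee_1$ are therefore $O(\lambda^2)$, with all their derivatives. So each $\eps_l-p^2/2-E_l$ is $O(\lambda^2)$ in $C_c^\infty$. With $\eps:=\operatorname{diag}(\eps_l)$, let
\[
H_0:=\sum_j\eps(p_j)+H_f,\qquad K:=H_0+\lambda W,\qquad\Pi:=\mathbf 1(H_0\le\Sigma_1),\qquad \Pi^\perp:=1-\Pi.
\]
On $\Ran\Pi$ we have $H_f\le1$ and $|p_j|<\nu$. The spaces $\cH_{\pm1}$ carry the norms $\|u\|_{\pm1}:=\|(H_0+1)^{\pm1/2}u\|$.

\subsection{The local norm}
For $r\in\R$ and $\hat k\in S^2$, let
\[
(bu)(r,\hat k):=(2\pi)^{-1/2}\int_0^\infty e^{\ii r\omega}\omega^{3/2}a(\omega\hat k)u\,d\omega,\qquad
C_ju:=\la r-\hat k\cdot x_j\ra^{-\mu}\,bu .
\]
These are elements of $L^2(\R\times S^2;\C^3\otimes\cH)$, and $b^*b=H_f$. The variable $r$ is the radial position of a photon, as in \cite{HS,Ge}. We define
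\[
[u]^2:=\sum_j\big(\|C_ju\|^2+\lambda^2\|P_ju\|^2\big)+\sum_{i<j}\|\la x_{ij}\ra^{-s}u\|^2+\|\Pi^\perp u\|_1^2=:\|\mathcal Cu\|^2 .
\]
Here $\mathcal C$ is the column of the operators that appear in the sum. Note that $[u]\lesssim\|u\|_1$. Hence $[\Pi u]\lesssim[u]$, and $[u]\lesssim\|u\|$ on $\Ran\Pi$.

\subsection{Kernels}
Let $\mathfrak h_0$ and $\mathfrak h_1$ be the Hilbert spaces of functions of $k$ with norms
\[
|g|_0:=\|\varpi g\|,\quad \varpi:=\omega^{-1/2}+\omega^2,\qquad
|g|_1^2:=|g|_{\rm loc}^2+\sum_{|\alpha|\le3}\|\la k\ra^2\hat\omega^{|\alpha|-3/4}\partial^\alpha g\|^2 ,
\]
where $|g|_{\rm loc}$ is the norm of $\omega^{1/2}g(\omega\hat k)$ in $L^2(S^2;H^\mu(0,\infty))$. No vanishing at $\omega=0$ is required in the last space. Thus $\mathfrak h_1$ contains $g_b$ and the kernels of $\psi_l'$, although the latter may behave like $\omega^{-1/2}$. We have $\|g\|\le|g|_0\lesssim|g|_1$.

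\begin{lemma}\label{legs}
For $g,g'\in\mathfrak h_1$ and $x\in\R^3$, we have $\|a_j(g)u\|\lesssim|g|_1\|C_ju\|$, and
\[
\Big|\int\bar g g'e^{\ii k\cdot x}dk\Big|\lesssim\la x\ra^{-3/2}|g|_1|g'|_1,\qquad
\Big|\int\bar g_b g'e^{\ii k\cdot x}dk\Big|\lesssim\la x\ra^{-11/4}|g'|_1 .
\]
\end{lemma}

\begin{proof}
Extend $\omega^{1/2}g$ to an element of $L^2(S^2;H^\mu(\R))$. This does not change $a_j(g)u$, which involves only $\omega>0$. The first bound then follows from Plancherel's theorem in $\omega$ and the Cauchy--Schwarz inequality. For the other two, localize to $\omega\sim\sigma$ for dyadic $\sigma\le1$, or to $\omega\ge1/2$, and integrate by parts three times. This gives the sums $\sum_\sigma\sigma^{3/2}\la\sigma x\ra^{-3}$ and $\sum_\sigma\sigma^{11/4}\la\sigma x\ra^{-3}$.
\end{proof}

In particular,
\begin{equation}\label{Wsmooth}
\|A_ju\|\lesssim\|C_ju\|,\qquad|\la v,\lambda Wu\ra|\lesssim[v][u].
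\end{equation}

For a symmetric kernel $\eta$ in $m\ge1$ photon variables, $|\eta|_1$ denotes its norm in $\mathfrak h_1\otimes\mathfrak h_0^{\otimes(m-1)}$; for $m=0$ it is the matrix norm. Let $a_j^*(\eta)$ be the associated monomial in $e^{-\ii k\cdot x_j}a^*(k)$. By Fourier transformation in $p$, a pure creation operator takes the form
\begin{equation}\label{rep}
X_j=\sum_m\int a_j^*(\eta_{m,\xi})\,e^{\ii\xi\cdot p_j}\,d\xi,\qquad
\|X_j\|_\cre:=\sum_m\mathbf B^m\sqrt{m!}\int\la\xi\ra^2|\eta_{m,\xi}|_1\,d\xi .
\end{equation}
Here $\mathbf B$ is a large constant depending only on $n$. Point masses at $\xi=0$ are allowed, so that $1$ and $A_j^*$ have finite norm. By the Cauchy--Schwarz inequality in $\xi$,
\begin{equation}\label{H4}
\|\Cr_j(\phi)\|_\cre\lesssim\sum_{l,m}\mathbf B^m\|\phi_l^{(m)}\|_{H^4(\R^3_p;\,|\cdot|_1)} .
\end{equation}

\section{The dressing transformation}\label{sec:dress}

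\subsection{Two lemmas}
We extend the identification $I$ to excited atoms by
\[
I_j:=1+\Cr_j\big(\theta(\psi_l-\ee_l\otimes\Omega)_{1\le l\le N}\big),\qquad I:=I_1\cdots I_n .
\]
The first lemma is proven in Appendix \ref{appA}.

\begin{lemma}\label{cloud}
$\|I_j-1\|_\cre\lesssim\lambda^{2/3}$. The term of $I_j-1$ without photons is $O(\lambda^2)$.
\end{lemma}

For a product $O$ of operators of one atom, $O_\an$ denotes the sum of those monomials in its Wick expansion that contain no creation operator. The \emph{constant term} is the sum of the monomials without any photon operator. In ${:}a_i(G)Y_i{:}$, the operator $a(k)$ is moved to the right without contraction.

\begin{lemma}\label{wick}
Let $X=\prod_jX_j$ and $Y=\prod_jY_j$, with pure creation operators satisfying $\|X_j\|_\cre,\|Y_j\|_\cre\le1$. For $u,v\in\Ran\Pi$ and $i\neq j$, the following hold.
\begin{itemize}
\item[(a)] $\|(H_0+1)Yu\|\lesssim\|u\|$ and $\|\la x_{ij}\ra^{-s}Yu\|\lesssim\|\la x_{ij}\ra^{-s}u\|$.
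\item[(b)] $|\la v,(X^*Y-\prod_j(X_j^*Y_j)_\an)u\ra|\lesssim[v]\,\|u\|$.
\item[(c)] $(X_j^*Y_j)_\an$ has norm $\lesssim 1$ on $\Ran\mathbf 1(H_f\le1)$. It differs from its constant term by an operator $O$ with $\|Ou\|\lesssim[u]$.
\item[(d)] $\|\la x_{ij}\ra^{s}[a_i(G),Y_j]\prod_{j'\neq j}Y_{j'}u\|\lesssim\|\la x_{ij}\ra^{-s}u\|$.
\item[(e)] If $Y_i$ is replaced by ${:}a_i(G)Y_i{:}$, then $\|Yu\|+\|(X_i^*Y_i)_\an u\|\lesssim[u]$, and (b) holds with $[v][u]$ on the right side.
\end{itemize}
\end{lemma}

\begin{proof}
Insert \eqref{rep}. In $X^*Y$, all translations $e^{\ii\xi\cdot p_j}$ can be placed next to $u$ or $v$. A translation changes $\|C_ju\|$ and $\|\la x_{ij}\ra^{-s}u\|$ by a factor $\lesssim\la\xi\ra^2$. We may therefore drop the translations and work at fixed positions.

If $H_f\le1$ on $u$, then
\begin{equation}\label{energy}
\int\omega_1\cdots\omega_m\|a(k_1)\cdots a(k_m)u\|^2dk\le\|u\|^2 .
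\end{equation}
So a Wick monomial, taken between such vectors, is bounded by the norm of its kernel in a tensor power of $\mathfrak h_0$. The bound \eqref{energy} also applies to $(bu)(r,\hat k)$. If one annihilation variable of atom $j$ is measured in $\mathfrak h_1$, the proof of Lemma \ref{legs} therefore allows us to replace $\|u\|$ by $\|C_ju\|$. The same holds for a creation variable and $v$.

The kernel obtained by contracting several kernels has norm at most the product of their norms. If the factors of $Y$ create $m_1,\dots,m_n$ photons, those of $X$ create $m_1',\dots,m_n'$, and $m$, $m'$ are the totals, then the number of contraction schemes is
\[
\sum_q\binom mq\binom{m'}q q!\le2^{m+m'}\sqrt{m!\,m'!}\le\prod_j(2\sqrt n)^{m_j+m_j'}\sqrt{m_j!\,m_j'!}.
\]
Hence the Wick expansion of $X^*Y$ converges absolutely. Taking $X=Y$ gives $\|Yu\|\lesssim\|u\|$ at fixed positions, and thus the second bound in (a). For the first one, note that $H_0+1\lesssim\prod_q(1+\omega_q)^2$ after photons $k_q$ have been added to a vector in $\Ran\Pi$. This factor is absorbed by $\varpi$ and $\mathbf B$.

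Each monomial in (b) contains an uncontracted creation operator or a contraction between two different atoms $i$, $j$. Since the kernels are symmetric, we can measure the variables concerned in $\mathfrak h_1$. In the first case we gain a factor $\|C_jv\|$. In the second, Lemma \ref{legs} gives a factor $\la x_{ij}\ra^{-3/2}$, which we attach to $v$. This proves (b), and (c) follows in the same way.

In (d), the contraction with $G$ gives a factor $\la x_{ij}\ra^{-11/4}\le\la x_{ij}\ra^{-2s}$. For (e), apply the preceding estimates to $a_i(g_b)u$, whose norm is $\lesssim\|C_iu\|$.
\end{proof}

\subsection{The operators $R$, $M$ and $L$}
Let $R:=HI-IH_0$ on $\Ran\Pi$. For one atom, $R-\lambda{:}a(G)I{:}$ is a pure creation operator. It is determined by its action on states without photons, which is given by the vectors $(H(p)-\eps_l)\psi_l$. For $l=1$ this vector vanishes. By \eqref{exc}, the one-atom operator is thus
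\[
R_j=\lambda{:}a_j(G)I_j{:}+\lambda A_j^*+\lambda^2T_jP_j,\qquad\|T_j\|_\cre\lesssim1 .
\]
For $n$ atoms it follows that
\begin{equation}\label{R}
R=VI+\lambda\sum_{i\neq j}[a_i(G),I_j]\prod_{j'\neq j}I_{j'}+\sum_i\Big(\prod_{j\neq i}I_j\Big)R_i .
\end{equation}
Lemmas \ref{cloud} and \ref{wick}, together with \eqref{Wsmooth}, give
\begin{equation}\label{R1}
\|(R-\lambda W)u\|\lesssim\kappa[u],\qquad u\in\Ran\Pi .
\end{equation}

This estimate has the local norm on one side only. The obstruction to a two-sided estimate consists of the terms of $I^*R$ that merely annihilate photons. To remove them, let $I_j':=\Cr_j((\theta\psi_l')_{l\ge2})$ and
\[
M_j:=(1-P_j)(I_j^*I_j)_\an+P_j+\lambda I_j'^*,\qquad M:=M_1\cdots M_n .
\]
The operators $M_j$ commute with each other.

\begin{lemma}\label{ML}
$M$ maps $\Ran\Pi$ bijectively onto itself. With $L:=[H_0,M]$, we have, for $u,v\in\Ran\Pi$,
\begin{align}
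\|(M^{\pm1}-1)u\|+\|Lu\|&\lesssim\lambda^{2/3}[u],\label{M1}\\
|\la v,(I^*I-M)u\ra|&\lesssim\lambda^{2/3}[v]\,\|u\|,\label{M2}\\
|\la v,(I^*R-L-\lambda W)u\ra|&\lesssim\kappa[v][u].\label{M3}
\end{align}
\end{lemma}

\begin{proof}
\emph{Invariance.} A monomial of $M_j$ does not raise the level. It annihilates photons of total momentum $q$ and energy at least $|q|$, and changes $p_j=p$ to $p+q$. The function $t\mapsto\eps_l(p+tq)+(1-t)|q|$ is non-increasing as long as $|p+tq|\le\nu$. Since the initial energy is at most $\Sigma_1<\nu^2/2$, the path cannot leave this ball for $0\le t\le1$. So $H_0$ does not increase, and $M_j\Ran\Pi\subset\Ran\Pi$.

\emph{Estimates on $M$.} For $|p|\le\nu$, the constant term of $M_j-1$ has the entries $\la\psi,\psi_l\ra=O(\lambda^{5/3})$, $l\ge2$, and no others. By Lemma \ref{wick}(c), we get $\|(M_j-1)u\|\lesssim\lambda^{2/3}[u]$. As $[\,\cdot\,]\lesssim\|\cdot\|$ on $\Ran\Pi$, the claims on $M^{\pm1}$ follow from a Neumann series.

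We have $P_jI_j^*=P_j+\lambda I_j'^*+O(\lambda^2)$, where the last term is a constant. By Lemma \ref{cloud},
\begin{equation}\label{anM}
(I_j^*I_j)_\an-M_j=P_j\,O(\lambda^{5/3})\quad\text{on }\Ran\mathbf 1(H_f\le1).
\end{equation}
Write $I_j=1+(I_j-1)$ and expand $I^*I$. The expression in Lemma \ref{wick}(b) vanishes for $X=Y=1$, and every other term contains a factor $I_j-1$. With \eqref{anM}, this proves \eqref{M2}.

\emph{Computation of $L_j:=[H_0,M_j]$.} We drop the index $j$. The kernels of $(1-P)O_\an$ are given by the matrix elements $\la v,Ou\ra$ in the one-atom space, with $v=f(p)\,\ee_1\otimes\Omega$. On $\Ran\Pi$, only initial and final momenta of length less than $\nu$ occur. For such $v$ we have $HIv=IH_0v$, and hence $\la v,[H_0,I^*I]u\ra=\la v,I^*Ru\ra$. Moreover, $[H_0,I']=-a^*(G_\uparrow)+P\,O(\lambda^2)P$ by the definition of $\psi_l'$. Therefore
\[
L_j=(1-P_j)(I_j^*R_j)_\an+\lambda a_j(G_\uparrow)+P_j\,O(\lambda^3)P_j\quad\text{on }\Ran\Pi .
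\]
Since $(A_j^*)_\an=0$, Lemma \ref{wick} gives $\|(I_j^*R_j)_\an u\|\lesssim\lambda^{2/3}[u]$. The bound on $L=\sum_i(\prod_{j\neq i}M_j)L_i$ follows.

Next consider $P_j(I_j^*R_j)_\an$. The first term of $R_j$ contributes $\lambda P_ja_j(G)=\lambda A_j+\lambda a_j(G_\uparrow)$, up to an error $\lesssim\lambda^{5/3}[u]$. The other two contribute a constant term, which is $O(\lambda^3)P_j$ by \eqref{exc}, and terms with an annihilation operator. The latter come from $\lambda I_j'^*\cdot\lambda^2T_jP_j$, and are $O(\lambda^3)P_j$ too. Thus
\begin{equation}\label{anR}
(I_j^*R_j)_\an=L_j+\lambda A_j+P_jQ_j,\qquad\|Q_ju\|\lesssim\lambda^{5/3}[u].
\end{equation}

\emph{Proof of \eqref{M3}.} By Lemma \ref{wick}(a),(d), the first two terms of \eqref{R} contribute $O(\kappa)[v][u]$ to $\la Iv,Ru\ra$. By Lemma \ref{wick}(b),(e), the $i$-th term of the last sum contributes
\[
\Big\la v,\Big(\lambda A_i^*+\prod_{j\neq i}(I_j^*I_j)_\an\,(I_i^*R_i)_\an\Big)u\Big\ra+O(\lambda^{2/3})[v][u].
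\]
Insert \eqref{anM} and \eqref{anR}, and use $\lambda\|P_jv\|\le[v]$. Up to an error of the same size, the operator in brackets becomes $\lambda A_i^*+\lambda A_i+(\prod_{j\neq i}M_j)L_i$. Summing over $i$ completes the proof.
\end{proof}

\subsection{The transformed Hamiltonian}
We define
\[
J:=IM^{-1}\Pi,\qquad\tilde I:=I\Pi+\Pi^\perp,\qquad U:=J^*+\Pi^\perp\tilde I^{-1}.
\]
By Lemma \ref{wick}(a) and \eqref{M1}, the operators $J-\Pi$, $\tilde I-1$ and $U-1$ have norm $\lesssim\lambda^{2/3}$ from $\cH_{-1}$ to $\cH_1$. So $\tilde I$ and $U$ are invertible on $\cH$ and on $\cH_{\pm1}$.

\begin{proposition}\label{normal}
For all $u,v\in\cH_1$,
\[
|\la u,(UHU^{-1}-K)v\ra|\lesssim\kappa[u][v].
\]
\end{proposition}

\begin{proof}
Let $Z:=U\tilde I$. Then $Z-1=(J^*I-1)\Pi+J^*\Pi^\perp$, and \eqref{M2} yields
\begin{equation}\label{Z}
\|(Z-1)v\|_1\lesssim\lambda^{2/3}[v].
\end{equation}
Hence $[v]\lesssim[Zv]$, and it suffices to show that $|\la u,(UH\tilde I-KZ)v\ra|\lesssim\kappa[u][v]$. We may assume that each of $u$, $v$ lies in $\Ran\Pi$ or in $\Ran\Pi^\perp$.

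\emph{Case $u\in\Ran\Pi^\perp$.} On $\Ran\Pi$ we have $H\tilde I-\tilde IK=R-\lambda W-(\tilde I-1)\lambda W$. On $\Ran\Pi^\perp$ this operator equals $H-H_0-\tilde I\lambda W$. By \eqref{R1} and \eqref{Wsmooth}, it follows in both cases that $\|(H\tilde I-\tilde IK)v\|_{-1}\lesssim\kappa[v]$. The claim now follows from \eqref{Z}, from $\|u\|_1\le[u]$, and from the identity
\[
\Pi^\perp(UH\tilde I-KZ)=\Pi^\perp\tilde I^{-1}(H\tilde I-\tilde IK)-\Pi^\perp K(Z-1).
\]

\emph{Case $u\in\Ran\Pi$.} Here
\[
\la u,(UH\tilde I-KZ)v\ra=\la(HJ-JH_0)u,\tilde Iv\ra-\la\lambda Wu,v\ra-\la\lambda Wu,(Z-1)v\ra .
\]
The last term is controlled by \eqref{Wsmooth} and \eqref{Z}. On $\Ran\Pi$,
\[
HJ-JH_0=(R-IM^{-1}L)M^{-1}.
\]
By \eqref{R1} and \eqref{M1}, $\|(HJ-JH_0-\lambda W)u\|\lesssim\kappa[u]$. This settles the case $v\in\Ran\Pi^\perp$. For $v\in\Ran\Pi$, we write
\[
I^*(HJ-JH_0)=(I^*R-L)M^{-1}-(I^*I-M)M^{-1}LM^{-1}
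\]
and apply \eqref{M1}--\eqref{M3} and \eqref{Wsmooth}.
\end{proof}

\section{The inductive resolvent estimate}\label{sec:ind}

The goal of this section is the following bound.

\begin{proposition}\label{resolvent}
$\|\mathcal C(K-z)^{-1}\mathcal C^*\|\lesssim1$ for $\Re z\le\Sigma_0$ and $\Im z\neq0$.
\end{proposition}

Since $K$ is self-adjoint, we may assume that $\Im z>0$. For $0\le m\le n$, let
\[
K_m:=H_0+\lambda\sum_{j\le m}(A_j+A_j^*)-\ii\lambda^2\sum_{j>m}P_j .
\]
In $K_m$, the first $m$ atoms are coupled to the field and the others are damped artificially. We prove by induction on $m$ that
\begin{equation}\label{ind}
\|\mathcal C(K_m-z)^{-1}\mathcal C^*\|\lesssim1 .
\end{equation}

\subsection{The first step}
The next lemma is proven in Appendix \ref{appB}.

\begin{lemma}\label{free}
Let $B$ and $B'$ be any of the operators $C_j$ and $\la x_{ij}\ra^{-s}$. For $\Re z\le\Sigma_2$ and $\Im z\neq0$, we have $\|B(H_0-z)^{-1}B'^*\|\lesssim1$.
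\end{lemma}

By the criterion for local smoothness, \cite[Theorem XIII.30]{RS}, this implies
\begin{equation}\label{freesmooth}
\int_\R\|Be^{-\ii tH_0}\Pi u\|^2dt\lesssim\|u\|^2 .
\end{equation}

On the subspace with exactly $\ell$ excited atoms, $\mathcal R_0:=(K_0-z)^{-1}$ equals $(H_0-z-\ii\ell\lambda^2)^{-1}$, so Lemma \ref{free} applies. If $\ell\ge1$, then $\lambda^2\|\mathcal R_0\|\le1$ and $\lambda^2\|B\mathcal R_0\|^2\le\|B(\Im\mathcal R_0)B^*\|\lesssim1$, and likewise for $\mathcal R_0^*$. Finally, $\Pi^\perp\mathcal R_0$ is uniformly bounded from $\cH_{-1}$ to $\cH_1$. This proves \eqref{ind} for $m=0$.

\subsection{Emission followed by absorption}
Assume \eqref{ind} for $m-1$. We write $x$, $p$, $P$, $A$ for the operators of atom $m$. For $l\ge2$ and $p^2/2+E_l<\Sigma_2$, let
\[
s_l(p):=\sum_{l'<l}\int\frac{|G_{l'l}(k)|^2\,dk}{E_{l'}-E_l+\omega-p\cdot k+k^2/2-\ii0}.
\]
On each ray the denominator has one simple zero, so $s_l$ is smooth. By \eqref{FGR}, $\Im s_l>0$. We keep $s_l$ on the set $p^2/2+E_l\le\Sigma_1$, and extend it from there to a smooth function on $\R^3$ with $\Im s_l\ge c>0$ that equals $\ii$ outside a compact set. Let $s_1:=0$ and $S:=\operatorname{diag}(s_l(p))$. We replace the artificial damping of atom $m$ by the true one:
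\[
\mathcal R(z):=\big(K_{m-1}+\lambda^2(\ii P-S)-z\big)^{-1}=\big(\eps(p)-\lambda^2S+K'-z\big)^{-1}.
\]
The operator $K'$ acts only on the field and the other atoms. It is normal, with $\Im K'\le0$ and $\Re K'\ge-C\lambda^2$. Thus $\mathcal R=\mathcal R(z)$ preserves the level of atom $m$, and $\lambda^2\|\mathcal RP\|\lesssim1$. With $\mathcal R':=(K_{m-1}-z)^{-1}$ and $D:=\ii P-S=PDP$, we have
\[
\mathcal R=\mathcal R'-\lambda^2\mathcal R'D\mathcal R'+\lambda^4\mathcal R'D\mathcal RD\mathcal R' .
\]
The induction hypothesis therefore gives
\begin{equation}\label{RR}
\|\mathcal C\mathcal R\mathcal C^*\|\lesssim1 .
\end{equation}
Let $\chi:=\mathbf 1(|\eps(p)+K'-z|\le\lambda^{1/2})$ be the projection onto the energy shell. By the functional calculus,
\begin{equation}\label{off}
\|\mathcal R(1-\chi)\|_{\cH_{-1}\to\cH_1}\lesssim\lambda^{-1/2}.
\end{equation}

\begin{lemma}\label{reabs}
There is an operator $S(z)$ with $\|S(z)\|\lesssim1$ such that, for every $\eta>0$ and all sufficiently small $\lambda$, we have $\|\chi(S(z)-S)\chi\|\le\eta$ and
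\[
\|(A\mathcal RA^*-S(z))w\|\le\eta\|w\|_1+C_\eta\|C_mw\|,\qquad w\in\cH_1 .
\]
\end{lemma}

\begin{proof}
We move the annihilation operator in $A$ to the right. The pull-through formula gives
\[
A\mathcal RA^*=S(z)+\mathcal X-\sum_{j<m}\mathcal Y_j\,\lambda P_j\mathcal RA^*,
\]
where
\begin{align*}
S(z)&:=\int G_\downarrow(k)^*e^{\ii k\cdot x}\,\mathcal R(z-\omega)\,e^{-\ii k\cdot x}G_\downarrow(k)\,dk,\\
\mathcal X&:=\int G_\downarrow(k)^*e^{\ii k\cdot x}\,\mathcal R(z-\omega)\,A^*a(k)\,dk,\\
\mathcal Y_j&:=\int G_\downarrow(k)^*e^{\ii k\cdot x}\,\mathcal R(z-\omega)\,e^{-\ii k\cdot x_j}G_{\downarrow,j}(k)\,dk ,
\end{align*}
and $G_{\downarrow,j}$ acts on atom $j$. In these three terms the atom absorbs, respectively, its own photon, a photon that was already present, and a photon emitted by atom $j$.

Choose $\theta_0\in C_c^\infty(\{|p|<\nu\})$ with $0\le\theta_0\le1$, equal to $1$ for $p^2/2\le\Sigma_2$. For $t\ge0$ put
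\[
f_t(p):=\theta_0(p)e^{-\ii t(\eps(p)-\lambda^2S)},\qquad\mathcal U_t:=\mathbf 1(\Re K'\le1)e^{-\ii tK'} .
\]
For $\tau\ge1$ we split the resolvent into a near and a far part:
\begin{equation}\label{split}
\mathcal R(z-\omega)=F_\tau(p,\omega)+\ii\int_\tau^\infty e^{\ii t(z-\omega)}f_t(p)\,\mathcal U_t\,dt .
\end{equation}
The near part $F_\tau$ is the sum of the integral over $[0,\tau]$ and of $(1-\theta_0\mathcal U_0)\mathcal R(z-\omega)$. In the latter term, the real part of the denominator is at least $c(1+p^2+|\Re K'|)$. Hence $F_\tau$ and each of its derivatives in $p$ and $\omega\ge0$ are bounded by $C_\tau(2+\Re K')^{-1}$.

Since $\Im s_l\ge c$ for $l\ge2$, the amplitudes $\theta_0e^{\ii t\lambda^2s_l}$ are bounded in $C_c^\infty$, uniformly in $t\ge0$ and $\lambda$. By stationary phase, the convolution kernel of $f_t(p)$ is $O(t^{-3/2})$. On the support of $f_t$, all velocities are at most $\nu+O(\lambda^2)$.

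\emph{The term $S(z)$.} Conjugation by $e^{\ii k\cdot x}$ replaces $p$ by $p-k$. So $S(z)$ is a matrix-valued function of $p$ and $\zeta:=z-K'$. In the far part, the phase $\omega+\eps_l(p-\omega\hat k)$ has $\omega$-derivative at least $c$, and the radial density vanishes like $\omega^3$ at zero. Two integrations by parts show that the far part is $O(\tau^{-1})$. Taking $\tau=1$ gives $\|S(z)\|\lesssim1$.

The conditions $|\eps_l(p)-\zeta|\le\lambda^{1/2}$ exclude each other for different $l$, so $\chi S(z)\chi$ is diagonal. For fixed $\tau$ the near part is uniformly continuous in $(\lambda,\zeta)$ on the relevant set. Consequently, the $l$-th diagonal entry tends to $s_l(p)$ as $\lambda\to0$, uniformly on the range of $\chi$. This proves the first claim.

\emph{The term $\mathcal X$.} The near part is $\int T(k)e^{\ii k\cdot x}a(k)\,dk$, with the bounded operators $T(k)=G_\downarrow(k)^*F_\tau(p-k,\omega)A^*$. The function $\omega^{1/2}T(\omega\hat k)$ is smooth on $[0,\infty)$, vanishes at $0$ and decreases rapidly. Its Fourier transform in $\omega$ has norm at most $C_\tau\la r\ra^{-2}$. So the near part of $\mathcal Xw$ is bounded by $C_\tau\|C_mw\|$.

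For the far part we regard vectors as functions of $x$, and write $g_x:=e^{-\ii k\cdot x}g$. Up to constant matrices, the matrix element of the integrand at time $t$ between $v$ and $w$ is bounded by a finite sum of terms
\[
Ct^{-3/2}\iint\|a(g_{b',x'})\,\mathcal U_t^*v(x)\|\ \|a(e^{\ii t\omega}g_{b,x})\,w(x')\|\,dx\,dx' .
\]
By Plancherel's theorem, $\int a^*(g_x)a(g_x)\,dx\lesssim H_f$ whenever $|g|^2\lesssim\omega$. By the Cauchy--Schwarz inequality, the double integral is thus
\[
\lesssim\|H_f^{1/2}\mathcal U_t^*v\|\,\|H_f^{1/2}w\|\lesssim\|v\|\,\|w\|_1 .
\]
Altogether,
\begin{equation}\label{X}
\|\mathcal Xw\|\le C\tau^{-1/2}\|w\|_1+C_\tau\|C_mw\| .
\end{equation}

\emph{The terms $\mathcal Y_j$.} In the near part, move $e^{\ii k\cdot x}$ to the right and integrate by parts twice in $k$. This bounds the near part of $\mathcal Y_jv$ by $C_\tau\|\la x_{mj}\ra^{-2}v\|$.

Up to constant matrices, the far integrand is a sum of terms $e^{\ii tz}\,\mathcal U_t\,\Delta(t,x_{mj})f_t(p)$, where
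\[
\Delta(t,y):=\int\bar g_bg_{b'}e^{\ii k\cdot y-\ii t\omega}dk,\qquad|\Delta(t,y)|\lesssim t^{-1}\la t-|y|\ra^{-1}.
\]
This bound follows by summing the usual estimate for the wave equation over dyadic frequencies. Let $T\le t\le2T$ with $T$ large, and let $\mathbf 1_t$ be the indicator function of $\big||x_{mj}|-t\big|\le T^{1/4}$. Outside this shell $|\Delta|\lesssim T^{-5/4}$, and inside it $|\Delta|\lesssim T^{-1}$. If $|t-t'|\ge T^{1/2}$, the shells at times $t$ and $t'$ are at distance at least $\frac{1+\nu}2|t-t'|$. By non-stationary phase, $\|\mathbf 1_tf_tf_{t'}^*\mathbf 1_{t'}\|\lesssim|t-t'|^{-2}$ in that case. For the other pairs $t,t'$ this norm is at most $1$. Schur's test now gives
\[
\int_T^{2T}\|\mathbf 1_tf_tv\|^2dt\lesssim T^{1/2}\|v\|^2,\qquad\text{hence}\qquad\int_T^{2T}\|\Delta(t,x_{mj})f_tv\|\,dt\lesssim T^{-1/4}\|v\| .
\]
Summing over dyadic $T\ge\tau$, we obtain $\|\mathcal Y_jv\|\le C\tau^{-1/4}\|v\|+C_\tau\|\la x_{mj}\ra^{-s}v\|$. For $v=\lambda P_j\mathcal RA^*w$, the bounds \eqref{RR} and \eqref{Wsmooth} give $\|v\|\lesssim\|w\|$ and $\|\la x_{mj}\ra^{-s}v\|\lesssim\lambda\|w\|$. Therefore
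\begin{equation}\label{Y}
\|\mathcal Y_j\,\lambda P_j\mathcal RA^*w\|\le(C\tau^{-1/4}+C_\tau\lambda)\|w\| .
\end{equation}
The second claim follows from \eqref{X} and \eqref{Y}, by choosing first $\tau$ large and then $\lambda$ small.
\end{proof}

\subsection{The induction step}
The operator $K_m$ is dissipative, so $u:=(K_m-z)^{-1}\mathcal C^*f$ is well defined and belongs to $\cH_1$. We have to show that $[u]\lesssim\|f\|$. Set
\[
w:=\lambda Pu,\qquad y:=Au+Sw,\qquad\rho:=(A\mathcal RA^*-S)w .
\]
These vectors lie in $\Ran P$. Since $K_m-z=\mathcal R^{-1}+\lambda^2S+\lambda A+\lambda A^*$, we have
\begin{equation}\label{u}
u=\mathcal R(\mathcal C^*f-\lambda y-A^*w).
\end{equation}
Applying $\lambda P$ and $A$ to this equation gives
\[
(1+\lambda P\mathcal RA^*)w=\lambda P\mathcal R(\mathcal C^*f-\lambda y),\qquad
(1+\lambda A\mathcal RP)y=A\mathcal R\mathcal C^*f-\rho .
\]
By \eqref{RR}, the operators $\lambda P\mathcal RA^*$ and $\lambda A\mathcal RP$ are uniformly bounded. The first strictly lowers the level of atom $m$ and the second strictly raises it. Their $N$-th powers vanish, so both equations are solved by finite Neumann series.

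The first equation and \eqref{u} yield $[u]\lesssim\|f\|+\lambda[\mathcal Ry]$. The second yields $\lambda[\mathcal Ry]\lesssim\|f\|+\lambda[\mathcal R\rho]$, because $\|\lambda A\mathcal R\rho\|\lesssim\lambda[\mathcal R\rho]$. With \eqref{RR} and \eqref{off}, we arrive at
\begin{equation}\label{u2}
[u]\lesssim\|f\|+\|\chi\rho\|+\lambda^{1/2}\|\rho\| .
\end{equation}
By the definition of the local norm, $\|y\|+\|w\|_1\lesssim[u]$ and $\|C_mw\|\le\lambda[u]$. By \eqref{u} and \eqref{off}, $\|(1-\chi)w\|\lesssim\lambda^{1/2}(\|f\|+[u])$. Inserting Lemma \ref{reabs} in \eqref{u2}, we find
\[
[u]\le C\|f\|+(C\eta+C_\eta\lambda^{1/2})[u].
\]
For small $\eta$ and then small $\lambda$, the last term is absorbed on the left side. This proves \eqref{ind} for $m$. Since $K_n=K$, Proposition \ref{resolvent} follows. \qed

\section{Existence and completeness of the wave operators}\label{sec:proof}

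We treat $t\to+\infty$. For $t\to-\infty$ one replaces $z$ by $\bar z$ and $K_0$ by $K_0^*$.

\subsection{Proof of Proposition \ref{sojourn}}
Let $\varphi\in\cH^\Sigma$ and $\varphi_t:=e^{-\ii tH}\varphi$. We prove the stronger estimate
\begin{equation}\label{smooth}
\int_0^\infty[U\varphi_t]^2dt\lesssim\|\varphi\|^2 .
\end{equation}
For $\Re z\le\Sigma_0$ and $\Im z>0$, put $v:=U(H-z)^{-1}\varphi$ and $v_0:=(K_0-z)^{-1}U\varphi$. Then
\[
(K-z)(v-v_0)=-(UHU^{-1}-K)v-(K-K_0)v_0 .
\]
By Proposition \ref{normal}, \eqref{Wsmooth} and the Riesz lemma, the right side equals $\mathcal C^*f$ for some $f$ with $\|f\|\lesssim\kappa[v]+[v_0]$. Proposition \ref{resolvent} gives $[v]\lesssim\kappa[v]+[v_0]$. For small $\kappa$, therefore, $[v]\lesssim[v_0]$.

We integrate over $\Re z$ at fixed $\Im z$. By \eqref{freesmooth} and the damping in $K_0$, we have $\int_0^\infty[e^{-\ii tK_0}\Pi u]^2dt\lesssim\|u\|^2$. By Plancherel's theorem, the integral of $[\Pi v_0]^2$ is $\lesssim\|\varphi\|^2$. The functional calculus gives the same bound for the integral of $\|\Pi^\perp v_0\|_1^2$ over $\Re z\le\Sigma_0$. For $\Re z>\Sigma_0$ we have directly $[v]\lesssim(\Re z-\Sigma)^{-1}\|\varphi\|$. So $\int_\R[v]^2\,d\Re z\lesssim\|\varphi\|^2$, uniformly in $\Im z>0$. Another application of Plancherel's theorem gives \eqref{smooth}. \qed

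\subsection{Proof of Theorem \ref{main}}
Let $\Pi_0:=\Pi\prod_j(1-P_j)$. The space $\Ran\Pi_0$ contains $\cH_\as^\Sigma$, and $H_0=H_\as$ on it. For $u\in\Ran\Pi_0$ put $u_t:=e^{-\ii tH_0}u$. By \eqref{freesmooth},
\begin{equation}\label{smooth0}
\int_0^\infty[u_t]^2dt\lesssim\|u\|^2 .
\end{equation}
The functions $[u_t]$ and $[U\varphi_t]$ are square integrable and uniformly continuous, so they tend to zero.

\emph{a) Existence and isometry.} By \eqref{R} and the proof of Lemma \ref{wick},
\[
\|Ru_t\|\lesssim\sum_{i<j}\|\la x_{ij}\ra^{-s}u_t\|+\sup_{b,j,\xi}\,\la\xi\ra^{-2}\|a_j(g_b)e^{\ii\xi\cdot p_j}u_t\| .
\]
Let $u$ have finitely many photons, with smooth momentum wave functions that are compactly supported away from the sets $k=0$ and $p_i=p_j$. Such vectors are dense in $\Ran\Pi_0$. On their support the atoms have distinct velocities, all of length less than $1$. By non-stationary phase, the two terms above are $O(t^{-s})$ and $O(t^{-2})$. Cook's argument shows that $W_+$ exists on $\Ran\Pi_0$, and it intertwines $H_0$ and $H$. By \eqref{M1} and \eqref{M2}, $\|Iu_t\|^2=\|u\|^2+O([u_t]\,\|u\|)$. Hence $W_+$ is isometric.

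\emph{b) Completeness.} Let $\varphi\in\cH^\Sigma$. By Proposition \ref{normal} and \eqref{Wsmooth},
\[
\Big|\frac d{dt}\la u_t,U\varphi_t\ra\Big|=|\la u_t,(UHU^{-1}-H_0)U\varphi_t\ra|\lesssim[u_t]\,[U\varphi_t].
\]
In view of \eqref{smooth} and \eqref{smooth0}, $e^{\ii tH_0}\Pi_0U\varphi_t$ converges in norm as $t\to\infty$. To identify the limit, note that $\la u_t,U\varphi_t\ra=\la Ju_t,\varphi_t\ra$ and that $\|(J-I)u_t\|\lesssim[u_t]\to0$. So the limit is $W_+^*\varphi$. Moreover, $\|(1-\Pi_0)U\varphi_t\|\lesssim\lambda^{-1}[U\varphi_t]\to0$. It follows that
\[
\|W_+^*\varphi\|=\lim_{t\to\infty}\|U\varphi_t\|\ge\tfrac12\|\varphi\| .
\]
By the intertwining property, $W_+\cH_\as^\Sigma\subset\cH^\Sigma$ and $W_+^*\cH^\Sigma\subset\cH_\as^\Sigma$. A vector of $\cH^\Sigma$ orthogonal to the closed subspace $W_+\cH_\as^\Sigma$ is thus annihilated by $W_+^*$, and must vanish.

\emph{c) Photon number.} By b), $\varphi_t-Iu_t\to0$ for some $u\in\cH_\as^\Sigma$. We can approximate $u$ by a vector $u'\in\cH_\as^\Sigma$ with finitely many photons. By Lemmas \ref{cloud} and \ref{wick}(a), the series for $I$ converges in norm on $\Ran\Pi$, so $\mathbf 1(N_f>r)Iu_t'\to0$ as $r\to\infty$, uniformly in $t$. On bounded time intervals the claim follows from compactness. \qed

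\appendix

\section{Proof of Lemma \ref{cloud}}\label{appA}

The levels $l\ge2$ contribute $O(\lambda)$ by the explicit formulas, and the term without photons was estimated in Section 2. It remains to bound \eqref{H4} for $\theta\psi^{(m)}$, $m\ge1$. Throughout, $p$ and $q$ denote momenta in a fixed ball of radius $\nu_1<1$ that contains a neighborhood of the support of $\theta$.

\subsection{Pull-through bounds}
For any $p'\in\R^3$ we have $\frac12(p'-P_f)^2\ge p\cdot(p'-P_f)-\frac12p^2$. Since $(1-\nu_1)H_f+\lambda\Phi\ge-C\lambda^2$, this gives
\begin{equation}\label{linear}
E(p')\ge p\cdot p'-\tfrac12p^2-C\lambda^2 .
\end{equation}
In particular $E\ge-C\lambda^2$, and $E(p')\ge\nu^2/2-C\lambda^2$ for $|p'|\ge\nu$. We also obtain
\begin{equation}\label{mass}
E(p-k)+|k|-E(p)\ge c|k|\qquad\text{for all }k .
\end{equation}
Indeed, for $|k|\le(1-\nu_1)/2$ this follows from $\nabla E(p)=p+O(\lambda^2)$. For larger $|k|$ it follows from \eqref{linear} and $E(p)\le p^2/2$.

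The iterated pull-through formula \cite{Fr} reads
\[
a(k_1)\cdots a(k_m)\psi=(-\lambda)^m\sum_{\pi\in S_m}D_{\pi,m}^{-1}G(k_{\pi m})\cdots D_{\pi,1}^{-1}G(k_{\pi1})\psi,
\]
where $D_{\pi,r}:=H(p-k_{\pi1}-\dots-k_{\pi r})+\omega_{\pi1}+\dots+\omega_{\pi r}-E(p)$. By \eqref{mass}, $D_{\pi,r}\ge c(\omega_{\pi1}+\dots+\omega_{\pi r})$. Moreover, $\|(\partial_{k_1}^\alpha D_{\pi,r})D_{\pi,r}^{-1}\|\lesssim\hat\omega_1^{-|\alpha|}$. We use the identity $\sum_\pi\prod_r(\omega_{\pi1}+\dots+\omega_{\pi r})^{-1}=\prod_r\omega_r^{-1}$, and absorb the factor $m^{|\alpha|}$ from Leibniz' rule in $C^m$. The result is
\begin{equation}\label{crude}
\|\partial_{k_1}^\alpha a(k_1)\cdots a(k_m)\psi\|\le(C\lambda)^m\,\hat\omega_1^{-|\alpha|}\prod_r\omega_r^{-1/2}e^{-c\omega_r^2},\qquad|\alpha|\le6 .
\end{equation}

\subsection{The soft-photon limit}
The bound \eqref{crude} just fails to control $|\cdot|_{\rm loc}$. We therefore extract the leading singularity, and show that
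\begin{equation}\label{soft}
\|a(k)\psi(p)-\gamma(p,k)\psi(p)\|\lesssim\omega^{-1/4},\qquad\gamma(p,k):=-\lambda\frac{\la\psi(p),G(k)\psi(p)\ra}{\omega-k\cdot\nabla E(p)} .
\end{equation}
Only small $\omega$ need to be considered. For small $\sigma>0$, let $Q$ project onto the states without photons of energy below $\sigma$. Let $H_\sigma(q):=QH(q)Q$ on $\Ran Q$, and let $\Theta$ be its spectral projection for $(-\infty,E(q)+c\sigma/2]$, with $c$ as in \eqref{mass}. For a unit vector $\phi\in\Ran\Theta$ and $\omega\ge\sigma$, the pull-through formula gives
\[
a(k)\phi=-\lambda\int_0^\infty e^{-t(H_\sigma(q-k)+\omega)}G(k)e^{tH_\sigma(q)}\phi\,dt .
\]
By \eqref{mass}, $\|a(k)\phi\|\lesssim\lambda\|G(k)\|/\omega$, so $\|N_f^{1/2}\phi\|\lesssim\lambda$. The vacuum component of $(H_\sigma(q)-E(q))\phi$ is $O(\sigma)$, which shows that $\|P\phi^{(0)}\|\lesssim\sigma+\lambda$. So every unit vector of $\Ran\Theta$ is close to a multiple of $\ee_1\otimes\Omega$, and $\Theta$ has rank at most one.

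Let $\mathcal E(\phi):=\la\phi,(H(q)-E(q))\phi\ra\ge0$. Since $\|(1-Q)H(q)Q\|\lesssim\sigma^2$, we have $\mathcal E(Q\phi)\le\mathcal E(\phi)+C\sigma^2\|\phi\|^2$. Hence, for every $\phi$ in the form domain,
\[
\|(Q-\Theta)\phi\|^2\lesssim\sigma^{-1}\mathcal E(\phi)+\sigma\|\phi\|^2 .
\]
By \eqref{crude}, $\|(1-Q)\psi\|\lesssim\sigma$. Taking $\phi=\psi(q)$, we see that $\|(1-\Theta)\psi(q)\|\lesssim\sigma^{1/2}$. So $\Theta$ projects onto a vector within $O(\sigma^{1/2})$ of $\psi(q)$, and
\begin{equation}\label{Qphi}
\|Q\phi\|^2\lesssim\sigma^{-1}\mathcal E(\phi)+\sigma\|\phi\|^2\qquad\text{for }\phi\perp\psi(q).
\end{equation}

Now let $q=p-k$. We have $(H(q)+\omega-E(p))a(k)\psi(p)=-\lambda G(k)\psi(p)$. As $E$ and $\psi$ are smooth, the component of $a(k)\psi(p)$ along $\psi(q)$ equals $\gamma(p,k)\psi(p)+O(\omega^{1/2})$. The orthogonal component $\phi$ satisfies, by \eqref{mass} and \eqref{Qphi},
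\begin{align*}
\mathcal E(\phi)+c\omega\|\phi\|^2&\le|\la\phi,G(k)\psi(p)\ra|\lesssim\omega^{1/2}\big(\|Q\phi\|+\sigma\|\phi\|\big)\\
&\lesssim\omega^{1/2}\big(\sigma^{-1/2}\mathcal E(\phi)^{1/2}+\sigma^{1/2}\|\phi\|\big).
\end{align*}
Thus $\|\phi\|^2\lesssim\sigma^{-1}+\sigma/\omega$. The choice $\sigma=\omega^{1/2}$ proves \eqref{soft}.

\subsection{Interpolation}
Write
\[
\theta\psi^{(m)}=m^{-1/2}\,\theta\,\gamma(p,k_1)\,\psi^{(m-1)}(k_2,\dots,k_m)+\sum_{\sigma\in2^{\mathbb Z}}\phi_{m,\sigma},
\]
where a smooth partition of unity localizes $\phi_{m,\sigma}$ to $\omega_1\sim\sigma$. Let $\xi$ and $y$ be the Fourier variables dual to $p$ and $k_1$, and let $\varpi':=\prod_{r\ge2}\varpi(k_r)$. From \eqref{crude}, \eqref{soft} and Theorem \ref{input}, respectively, we get the following bounds in $L^2(dp\,dk)$:
\[
\|\la\hat\sigma y\ra^6\varpi'^{\,3/2}\phi_{m,\sigma}\|\le(C\lambda)^m\hat\sigma\la\sigma\ra^{-9},\qquad
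\|\phi_{m,\sigma}\|\lesssim\hat\sigma^{5/4},\qquad
\|\la\xi\ra^{120}\phi_{m,\sigma}\|\lesssim1 .
\]
The constants do not depend on $m$ or $\sigma$, and the weights commute. H\"older's inequality with the exponents $2/3$, $3/10$ and $1/30$ gives
\[
\|\la\xi\ra^4\la\hat\sigma y\ra^4\varpi'\phi_{m,\sigma}\|\lesssim(C\lambda)^{2m/3}\hat\sigma^{25/24}\la\sigma\ra^{-6}.
\]
If $g$ is supported in $\omega\sim\sigma$, then $|g|_1\lesssim\hat\sigma^{-1/2-\mu}\la\sigma\ra^2\|\la\hat\sigma y\ra^3g\|$. Since $1/2+\mu<25/24$, the sum over $\sigma$ converges in $H^4(\R_p^3;|\cdot|_1)$ and is $\lesssim(C\lambda)^{2m/3}$.

The function $\omega^{1/2}\gamma$ is a Gaussian in $\omega$ times a smooth function of $(p,\hat k)$. So $\gamma$ is $O(\lambda)$ in $\mathfrak h_1$, with all its $p$-derivatives. The same interpolation, without \eqref{soft}, bounds $\theta\psi^{(m-1)}$ in $H^4(\R_p^3;\mathfrak h_0^{\otimes(m-1)})$ by $C(C\lambda)^{2(m-1)/3}$. Altogether, the right side of \eqref{H4} is $\lesssim\sum_{m\ge1}\mathbf B^m(C\lambda)^{2m/3}\lesssim\lambda^{2/3}$. \qed

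\section{Proof of Lemma \ref{free}}\label{appB}

All operators involved preserve the levels. We fix these and denote the dispersion law of atom $j$ by $\eps_{(j)}$.

\subsection{Two pair weights}
Here we follow \cite{IO}. The phases $\eps_{(i)}(q)$ and $\eps_{(i)}(q)+\eps_{(j)}(q'-q)$ are quadratic up to terms that are small in $C_c^\infty$, modulo translations. By stationary phase, their propagators have kernels $O(|t|^{-3/2})$ for $|t|\ge1$, uniformly in $q'$. Suppose that the pairs $\{i,j\}$ and $\{i',j'\}$ are not disjoint. If they coincide, fix their total momentum. If they share one atom, commute the propagators of the other atoms to the outside and fix their positions. In both cases, a Hilbert--Schmidt estimate gives
\[
\|\la x_{ij}\ra^{-\beta}e^{-\ii tH_0}\la x_{i'j'}\ra^{-\beta}\|\lesssim\la t\ra^{-3/2},\qquad\beta>3/2 .
\]
By interpolation, the weights $\la\cdot\ra^{-s}$ give the decay $\la t\ra^{-3s/2\beta}$. This is integrable if $\beta$ is close to $3/2$, which proves the resolvent bound for all non-real $z$. In particular, each $\la x_{ij}\ra^{-s}$ is $H_0$-smooth.

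For disjoint pairs, $B'$ commutes with $B(t):=e^{\ii tH_0}Be^{-\ii tH_0}$. Split $H_0=H_B+H_B'$, where $H_B$ is the energy of the two atoms in $B$. Then
\[
|\la v,Be^{-\ii tH_0}B'u\ra|\le\|B'e^{\ii tH_B'}v\|\,\|Be^{-\ii tH_B}u\|=\|B'e^{\ii tH_0}v\|\,\|Be^{-\ii tH_0}u\| .
\]
By smoothness, the time integral of the right side is $\lesssim\|v\|\,\|u\|$.

\subsection{A photon weight}
We first modify the dispersion laws for $|p|>\nu$, so that they become constant at infinity, remain larger than $\nu^2/2-C\lambda^2$ there, and satisfy $|\nabla\eps_{(j)}|\le\beta_0<1$ everywhere. For $\Re z\le\Sigma_2$ this changes the resolvent by $O((1+H_f)^{-1})$, which is harmless because $b^*b=H_f$. We keep the symbol $H_0$. For the same reason, it suffices to estimate
\[
u:=(H_0-z)^{-1}\chi_0(H_f)B^*f,
\]
where $\chi_0\in C_c^\infty((-1,2))$ is real and equals $1$ on $[0,1]$.

We use a positive commutator in the radial photon position. For large $\ell$, let
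\[
\phi(r):=\la r/\ell\ra^{-\mu},\qquad\vartheta(r):=\int_0^r\phi^2,\qquad\mathcal A:=b^*\vartheta_jb,
\]
where $\phi_j$ and $\vartheta_j$ denote these functions evaluated at $r-\hat k\cdot x_j$. Since $\mu>1/2$, $\vartheta$ is bounded. From $bH_f=(H_f-\ii\partial_r)b$ we get $\ii[H_f,\mathcal A]=b^*\phi_j^2b$. Next,
\[
\vartheta(r')-\vartheta(r)=\phi(r)\phi(r')\big(r'-r+O(\ell^{-1}\la r'-r\ra^4)\big).
\]
Up to a constant, $\eps_{(j)}(p_j)$ is convolution with a Schwartz function. Hence
\[
\ii[\eps_{(j)}(p_j),\vartheta_j]=\phi_j\big(-\hat k\cdot\nabla\eps_{(j)}(p_j)+O(\ell^{-1})\big)\phi_j .
\]
For fixed large $\ell$, we conclude that $\|C_ju\|^2\lesssim\la u,\ii[H_0,\mathcal A]u\ra$. Since $H_f\le2$ on $u$, it follows that
\begin{equation}\label{mor}
\|C_ju\|^2\lesssim|\la f,B\chi_0(H_f)\mathcal Au\ra|+|\Im z|\,\|u\|^2,\qquad
|\Im z|\,\|u\|^2\le|\la f,B\chi_0(H_f)u\ra| .
\end{equation}

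We claim that $\|B\chi_0(H_f)u\|+\|B\chi_0(H_f)\mathcal Au\|\lesssim\|Bu\|$. A pair weight commutes with $H_f$ and $\mathcal A$, so the claim is clear in that case. For $B=C_i$, let $\omega=-\ii\partial_r$ and $\omega_+=\max(\omega,0)$, and choose $\chi_1\in C_c^\infty(\R)$ equal to $1$ on $[0,2]$. The commutation relations give
\[
b\,\chi_0(H_f)=\chi_0(H_f+\omega)\,\mathbf 1(H_f\le2)\,\chi_1(\omega)\,b,\qquad
b\,\mathcal A=(\mathcal A+\omega_+\vartheta_j)\,b .
\]
The operators $\chi_0(H_f+\omega)$, $\chi_1(\omega)$ and $\chi_1(\omega)\omega_+$ are convolutions in $r$ with kernels of norm $O(\la r\ra^{-2})$. As $\mu<1$, they are bounded on $L^2$ with the weight $\la r-\hat k\cdot x_i\ra^{-\mu}$. The operators $\vartheta_j$ and $\mathbf 1(H_f\le2)\mathcal A\mathbf 1(H_f\le2)$ are bounded and commute with this weight. The claim follows.

Now \eqref{mor} gives
\[
\|C_ju\|^2\lesssim\|Bu\|\,\|f\|\qquad\text{for every }j.
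\]
If $B=C_i$, the choice $j=i$ shows that $\|Bu\|\lesssim\|f\|$. If $B$ is a pair weight, this bound was proven above. In both cases we obtain $\|C_ju\|\lesssim\|f\|$ for every $j$. The remaining combination, with a pair weight on the left and a photon weight on the right, follows by taking adjoints. \qed

\begin{thebibliography}{99}

\bibitem{Al} S. Albeverio, Scattering theory in a model of quantum fields. I, \emph{J. Math. Phys.} 14 (1973), 1800--1816.

\bibitem{BFFS} M. Ballesteros, J. Faupin, J. Fr\"ohlich and B. Schubnel, Quantum electrodynamics of atomic resonances, \emph{Comm. Math. Phys.} 337 (2015), 633--680.

\bibitem{DG} J. Derezi\'nski and C. G\'erard, Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians, \emph{Rev. Math. Phys.} 11 (1999), 383--450.

\bibitem{DGK} W. De Roeck, M. Griesemer and A. Kupiainen, Asymptotic completeness for the massless spin-boson model, \emph{Adv. Math.} 268 (2015), 62--84.

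\bibitem{DK} W. De Roeck and A. Kupiainen, Approach to ground state and time-independent photon bound for massless spin-boson models, \emph{Ann. Henri Poincar\'e} 14 (2013), 253--311.

\bibitem{DP1} W. Dybalski and A. Pizzo, Coulomb scattering in the massless Nelson model I. Foundations of two-electron scattering, \emph{J. Stat. Phys.} 154 (2014), 543--587.

\bibitem{DP2} W. Dybalski and A. Pizzo, Coulomb scattering in the massless Nelson model IV. Atom-electron scattering, arXiv:1902.08799.

\bibitem{FFS} J. Faupin, J. Fr\"ohlich and B. Schubnel, Analyticity of the self-energy in total momentum of an atom coupled to the quantized radiation field, \emph{J. Funct. Anal.} 267 (2014), 4139--4196.

\bibitem{FS} J. Faupin and I. M. Sigal, On Rayleigh scattering in non-relativistic quantum electrodynamics, \emph{Comm. Math. Phys.} 328 (2014), 1199--1254.

\bibitem{Fri} K. O. Friedrichs, \emph{Perturbation of Spectra in Hilbert Space}, Amer. Math. Soc., Providence, 1965.

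\bibitem{Fr} J. Fr\"ohlich, On the infrared problem in a model of scalar electrons and massless, scalar bosons, \emph{Ann. Inst. H. Poincar\'e A} 19 (1973), 1--103.

\bibitem{FGS1} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic completeness for Rayleigh scattering, \emph{Ann. Henri Poincar\'e} 3 (2002), 107--170.

\bibitem{FGS2} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic completeness for Compton scattering, \emph{Comm. Math. Phys.} 252 (2004), 415--476.

\bibitem{FGS3} J. Fr\"ohlich, M. Griesemer and B. Schlein, Rayleigh scattering at atoms with dynamical nuclei, \emph{Comm. Math. Phys.} 271 (2007), 387--430.

\bibitem{Ge} C. G\'erard, On the scattering theory of massless Nelson models, \emph{Rev. Math. Phys.} 14 (2002), 1165--1280.

\bibitem{HS} M. H\"ubner and H. Spohn, Spectral properties of the spin-boson Hamiltonian, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 62 (1995), 289--323.

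\bibitem{IO} R. J. Iorio and M. O'Carroll, Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials, \emph{Comm. Math. Phys.} 27 (1972), 137--145.

\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966), 258--279.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, New York, 1978.

\bibitem{Sp} H. Spohn, Asymptotic completeness for Rayleigh scattering, \emph{J. Math. Phys.} 38 (1997), 2281--2296.

\end{thebibliography}

\end{document}
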